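\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\CC{\mathbb{C}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cH{\mathcal{H}}
\newcommand\cI{\mathcal{I}}
\newcommand\cO{\mathcal{O}}
\newcommand\cP{\mathcal{P}}
\newcommand\cT{\mathcal{T}}
\newcommand\cY{\mathcal{Y}}
\newcommand\fg{\mathfrak{g}}
\newcommand\fS{\mathfrak{S}}
\newcommand\rD{\mathrm{D}}
\newcommand\rH{\mathrm{H}}
\newcommand\rO{\mathrm{O}}
\newcommand\tH{\widetilde{\mathrm{H}}}
\newcommand\tO{\widetilde{\mathrm{O}}}
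\DeclareMathOperator\CH{CH}
\DeclareMathOperator\NS{NS}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Tor{Tor}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\Spin{Spin}
\DeclareMathOperator\Spf{Spf}
\DeclareMathOperator\ch{ch}
\DeclareMathOperator\td{td}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\id{id}
\DeclareMathOperator\rank{rank}

\title[Bloch's conjecture for autoequivalences on Hilbert schemes]{Bloch's conjecture for autoequivalences on Hilbert schemes of K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a complex projective K3 surface. We prove Bloch's conjecture for all (anti-)symplectic derived autoequivalences of the Hilbert scheme $S^{[n]}$: on each graded piece of $\CH_0(S^{[n]})$, they act by the scalar that is read off from holomorphic forms. The only pairs $(S,n)$ left out are those where $n\geq2$, $S$ has Picard number one and degree $2d$, and $d(n-1)$ is a square. The case $n=1$ is the conjecture studied by Li, Yu and Zhang, for every Picard number.

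The result follows from a statement in all codimensions. For $n\geq 2$, the kernel of such an autoequivalence has the same class in algebraic $K$-theory as a composition of shifts, line bundle twists, the sign involution and spherical twists coming from $S$. In particular this class is tautological.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Bloch's conjecture for autoequivalences on K3 surfaces}
Let $S$ be a complex projective K3 surface with transcendental lattice $T$. Chow groups are taken with rational coefficients, which by Roitman's theorem loses nothing for the zero-cycles considered here. An autoequivalence of $\rD^b(S)$ acts on $T$ and on $\CH_0(S)_{\hom}$ through the Mukai vector of its kernel. Li, Yu and Zhang studied the following case of Bloch's conjecture.

\begin{conjecture}[{\cite[Conjecture 1.1]{LYZ}}]\label{conj}
An autoequivalence of $\rD^b(S)$ acts as $\pm\id$ on $T$ if and only if it acts as $\pm\id$, with the same sign, on $\CH_0(S)_{\hom}$.
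\end{conjecture}

The closest earlier results are these:
\begin{itemize}
\item (Voisin \cite{Vo12}, Huybrechts \cite{Hu12}) symplectic automorphisms of finite order;
\item (Li--Yu--Zhang \cite[Theorem 1.3]{LYZ}) all autoequivalences, if $\rank\NS(S)\geq3$ or $S$ has a Jacobian fibration;
\item (Chen--Li \cite{CL}) all automorphisms, and all autoequivalences if $\NS(S)$ is anisotropic of rank two.
\end{itemize}
We regard Conjecture \ref{conj} as the two-dimensional case of a question about Hilbert schemes, and treat that question in every dimension.

\subsection{Bloch's conjecture for autoequivalences on Hilbert schemes}
Let $Y=S^{[n]}$, with symplectic form $\sigma$, and let $o\in S$ represent the Beauville--Voisin class. There is a decomposition \cite[\S2]{Vo16}
\[
\CH_0(Y)=\CH_0(S^{(n)})=\bigoplus_{i=0}^n\CH_0(Y)_i,\qquad \CH_0(Y)_i=\big\langle(x_1-o,\dots,x_i-o,o,\dots,o)\big\rangle .
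\]
Let $\Phi$ be an autoequivalence of $\rD^b(Y)$ with kernel $P$. Let $v_{2n}(P)\in\CH^{2n}(Y\times Y)$ be the middle component of its Mukai vector $v(P)$. Define an operator $\Phi^{\CH}$ and numbers $\lambda_i(\Phi)$ by
\[
\Phi^{\CH}=v_{2n}(P)_*:\CH_0(Y)\to\CH_0(Y),\qquad v_{2n}(P)^*\sigma^i=\lambda_i(\Phi)\,\sigma^i .
\]
We call $\Phi$ \emph{(anti-)symplectic} if its action on the extended Mukai lattice restricts to $\pm\id$ on $T$; see \S\ref{ss:lattice}. Bloch's conjecture predicts that $\sigma^i$ then governs the action on $\CH_0(Y)_i$. We prove this under the condition
\begin{equation}\tag{$*$}\label{star}
n=1,\quad\text{or}\quad\rank\NS(S)\geq2,\quad\text{or}\quad\NS(S)=\langle2d\rangle\text{ and }d(n-1)\text{ is not a square.}
\end{equation}

\begin{theorem}\label{thm:main}
Assume \eqref{star}, and let $\Phi$ be an (anti-)symplectic autoequivalence of $\rD^b(S^{[n]})$. There is $a\in\QQ$ such that $\lambda_i(\Phi)=\pm a^{n-i}$, with a sign independent of $i$, and
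\[
\Phi^{\CH}=\lambda_i(\Phi)\cdot\id\quad\text{on }\CH_0(S^{[n]})_i,\qquad 0\leq i\leq n .
\]
In particular, Conjecture \ref{conj} holds for every $S$.
\end{theorem}

Anti-autoequivalences are covered by composing with the derived dual, as in \cite{LYZ}. The results of \cite{LYZ,CLZZ} in higher dimension concern birational automorphisms, and are obtained by lifting these to the surface. A general autoequivalence of $Y$ has no such lift.

\subsection{Cycles of arbitrary codimension}
Let $n\geq2$. Through the McKay correspondence, an autoequivalence $\Psi$ of $\rD^b(S)$ induces an autoequivalence $\Psi^{[n]}$ of $\rD^b(Y)$, and the sign character of $\fS_n$ induces an involution. We call an autoequivalence \emph{standard} if it lies in the group generated by shifts, line bundle twists, the sign involution, and the functors $T_E^{[n]}$, where $T_E$ is the twist along a spherical vector bundle on $S$.

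\begin{theorem}\label{thm:gen}
Assume \eqref{star} and $n\geq2$. For every (anti-)symplectic autoequivalence of $\rD^b(Y)$ there is a standard autoequivalence whose kernel has the same class in $K_0(Y\times Y)$.
\end{theorem}

\begin{corollary}\label{cor:lin}
Assume \eqref{star}. Assume also that $n\leq\rank T$, or that $S$ has finite-dimensional motive. Let $P_1,\dots,P_k$ be kernels of (anti-)symplectic autoequivalences of $\rD^b(Y)$. Then every $\QQ$-linear relation among the $v(P_j)$ in $\rH^*(Y\times Y,\QQ)$ already holds in $\CH^*(Y\times Y)$.
\end{corollary}

The corollary depends only on the derived category. It therefore applies to every variety of $K3^{[n]}$-type that is derived equivalent to $Y$.

The overall plan is that of Huybrechts \cite{Hu10,Hu12} and Li--Yu--Zhang: first show that the cohomological action determines the action on cycles, then find generators of an orthogonal group in the manner of Kneser \cite{Kn81}. The work of Taelman \cite{Ta} and Beckmann \cite{Be} supplies the orthogonal group for $Y$. The lattice of $Y$ has one more dimension than that of $S$, so the congruence subgroup property is available even when $S$ has Picard number one. We do not settle the pairs excluded by \eqref{star}; see \S\ref{ss:open}.

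\subsection*{Organization of the paper}
Section \ref{sec:prelim} reviews the action of autoequivalences on cohomology. Section \ref{sec:rigid} shows that this action determines the class of the kernel up to sign. Section \ref{sec:taut} proves Bloch's conjecture for standard autoequivalences. Section \ref{sec:arith} contains the arithmetic, and Section \ref{sec:proof} assembles the proofs.

\section{Autoequivalences of Hilbert schemes}\label{sec:prelim}

In this section and the next, $n\geq2$.

\subsection{The extended Mukai lattice}\label{ss:lattice}
Put $\tH=\QQ\alpha\oplus\rH^2(Y,\QQ)\oplus\QQ\beta$. Here $\rH^2$ carries the Beauville--Bogomolov form, and $\alpha,\beta$ are isotropic, orthogonal to $\rH^2$, with $(\alpha,\beta)=-1$. The Looijenga--Lunts--Verbitsky algebra $\mathfrak{so}(\tH)$ acts on $\rH^*(Y,\QQ)$. It contains the grading operator, the cup products $e_x$ with $x\in\rH^2$, and the subalgebra $\fg=\mathfrak{so}(\rH^2)$. The algebra $\fg$ acts by derivations and kills the Chern classes. Over $\mathbb R$, it is spanned by the Weil operators of the deformations of $Y$ \cite{Ve96}.

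By \cite{Ta}, the action $\Phi^{\rH}$ of an autoequivalence on cohomology normalizes $\mathfrak{so}(\tH)$. It acts there as conjugation by a Hodge isometry $g_\Phi$ of $\tH$, which we consider up to sign. The subalgebra of $\rH^*(Y,\QQ)$ generated by $\rH^2$ embeds in $\Sym^n\tH$, and $\Phi^{\rH}$ acts on it as $\pm\Sym^ng_\Phi$. If $\Phi$ is (anti-)symplectic, we fix the sign of $g_\Phi$ by requiring $g_\Phi|_T=\id$.

Write $\rH^2(Y,\ZZ)=\rH^2(S,\ZZ)\oplus\ZZ\delta$, where $2\delta$ is the exceptional divisor and $\delta^2=2-2n$. Put $B_x=\exp(e_x)\in\rO(\tH)$ and $q(x)=x^2/2$. We use the coordinates
\[
(r,x,s):=B_{-\delta/2}(r\alpha+x+s\beta).
\]
Then
\[
q(r,x,s)=q(x)-rs,\qquad B_a(r,x,s)=\big(r,\ x+ra,\ s+(x,a)+rq(a)\big).
\]
Let $\Lambda=U\oplus\rH^2(Y,\ZZ)$ be the lattice of vectors with integral coordinates. The hyperbolic plane $U$ is spanned by $e=(1,0,0)$ and $f=(0,0,1)$. The algebraic part of $\Lambda$ is $N=U\oplus\NS(Y)$. We identify $U\oplus\rH^2(S,\ZZ)$ with the Mukai lattice of $S$.

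\subsection{Induced actions of standard autoequivalences}
Let $X=(Y\times_{S^{(n)}}S^n)_{\rm red}$, with projections $\mu:X\to Y$ and $\nu:X\to S^n$. By \cite{BKR,Ha}, the map $\mu$ is finite and flat, its dualizing sheaf $\omega_\mu$ is invertible, and
\[
b=(\mu_*L\nu^*(-))^{\fS_n}:\rD^b_{\fS_n}(S^n)\to\rD^b(Y)
\]
is an equivalence. If $\Psi$ has kernel $Q$, then $\Psi^{[n]}$ is defined by requiring $b^{-1}\Psi^{[n]}b$ to have kernel $\bigoplus_{\tau\in\fS_n}(1\times\tau)^*Q^{\boxtimes n}$ \cite{Pl}.

\begin{theorem}[{Beckmann \cite[\S\S7--8]{Be}}]\label{thm:beck}
All isometries being taken up to sign, the following hold.
\begin{enumerate}
\item Every $g_\Phi$ preserves $\Lambda$.
\item The twist by a line bundle $L$ acts as $B_{c_1(L)}$. The functor $\Psi^{[n]}$ fixes $(0,\delta,0)$ and acts as $\Psi^{\rH}$ on the Mukai lattice of $S$. The sign involution acts as the reflection in $(0,\delta,0)$.
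\item Every product of Eichler transvections of $\Lambda$ is induced by an operator on $\rH^*(Y,\QQ)$ that is a composition of parallel transports and derived equivalences.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:disc}
Every $g_\Phi$ acts as $\pm\id$ on $\Lambda^\vee/\Lambda\cong\ZZ/(2n-2)$.
\end{lemma}

\begin{proof}
We may assume $n\geq4$, and we follow Markman's argument for monodromy operators. Eichler transvections act trivially on $\Lambda^\vee/\Lambda$. By Eichler's criterion \cite[Proposition 3.3]{GHS}, we can multiply $g_\Phi$ by transvections so that it fixes $e$ and $f$. It then equals
\[
B_{-\delta/2}\,g_0\,B_{\delta/2}=B_{(g_0\delta-\delta)/2}\,g_0
\]
for some $g_0\in\rO(\rH^2(Y,\ZZ))$, extended so as to fix $\alpha$ and $\beta$. The vector $(g_0\delta-\delta)/2$ is integral, since $\delta/2$ is the only element of order two in the discriminant group. Hence $g_0$ is induced by a composition $F$ of parallel transports and derived equivalences.

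The operator $F$ is graded, and $F(xz)=g_0(x)F(z)$ for $x\in\rH^2$. It preserves the lattice of Mukai vectors of topological $K$-classes. As $\rH^*(Y,\ZZ)$ is torsion-free and concentrated in even degrees, the leading terms of this lattice are exactly the integral classes. So $F$ acts on $Q^4=\rH^4(Y,\ZZ)/\Sym^2\rH^2(Y,\ZZ)$.

By \cite[Theorem 9.3]{Ma}, $Q^4$ is a unimodular lattice of rank $24$. It contains $\rH^2(Y,\ZZ)$ as the orthogonal complement of the class of $c_2(Y)$. This embedding is equivariant up to sign for the monodromy group, and hence equivariant for $\fg$. By Schur's lemma, $F$ acts on this copy of $\rH^2$ as a multiple of $g_0$, and on its orthogonal complement as a scalar. Both constants are $\pm1$, because $F$ preserves $Q^4$. Thus $F$ is an isometry of $Q^4$, and the gluing of the two discriminant groups gives the claim.
\end{proof}

\section{From cohomology to $K$-theory}\label{sec:rigid}

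\begin{theorem}\label{thm:rigid}
Let $\Phi$ be an autoequivalence of $\rD^b(Y)$ with kernel $P$. Suppose that one of $\pm g_\Phi$ fixes $\alpha$ and $\beta$ and acts as $\epsilon\in\{\pm1\}$ on $\rH^2(Y,\QQ)$. Then $\epsilon=1$, and $[P]=\pm[\cO_\Delta]$ in $K_0(Y\times Y)$.
\end{theorem}

For K3 surfaces this is the content of \cite{HMS,Hu10}, where $P$ is deformed in a non-algebraic formal direction. We do the same, and add an auxiliary gerbe as in \cite{Re} and \cite[\S3.2]{LYZ}.

\subsection{Invariant cycles}
A cohomology class on $Y\times Y$ is called \emph{invariant} if it is killed by the diagonal action of $\fg$.

\begin{lemma}\label{lem:cycles}
Let $Z$ be an effective cycle of pure dimension on $Y\times Y$ whose class is invariant. Then each component of $Z$ is a point, a fibre of a projection, the diagonal, or $Y\times Y$.
\end{lemma}

\begin{proof}
Give both factors the same hyper-K\"ahler metric. The class of $Z$ is $SU(2)$-invariant. By Wirtinger's inequality, each component of $Z$ is therefore analytic for all complex structures on the twistor line \cite{Ve95}. We may repeat this along a chain of twistor lines, and such chains reach every deformation of $Y$ \cite{Ve96}. So we may replace $Y$ by a very general deformation $Y'$. This has no proper subvariety of positive dimension \cite{Ve98}. It has no nontrivial automorphism either, since automorphisms act faithfully on $\rH^2$ and the only Hodge isometries are $\pm\id$.

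A component not dominating both factors is now a point or a fibre. A component dominating both, other than $Y'\times Y'$, is finite over both. Its normalization is \'etale over each factor, by purity of the branch locus. Since $Y'$ is simply connected, this component is the graph of an automorphism, so it is the diagonal.
\end{proof}

\subsection{Deforming the kernel}
Let $\Phi$ be as in Theorem \ref{thm:rigid}. Then $\Phi^{\rH}$ is graded, commutes with $\fg$, and satisfies $\Phi^{\rH}e_x=\epsilon e_x\Phi^{\rH}$. Choose a primitive line bundle $L$ on $Y$, and put $M=L^{-1}\boxtimes L^{\epsilon}$. These properties imply that
\begin{equation}\label{eq:inv}
\ch(P)\text{ is invariant},\qquad c_1(M)\ch(P)=0\quad\text{in }\rH^*(Y\times Y,\QQ).
\end{equation}
Fix an integer $m>\sum_j\rank\cH^j(P)$, and let $R=\CC[[t]]$. Choose a formal deformation $\cY\to\Spf R$ of $Y$ whose period lies in no proper closed subvariety of the period quadric. The $\mu_m$-gerbe of $m$-th roots of $M$ extends to a $\mu_m$-gerbe $\cG$ over $\cY\times_R\cY$, since nilpotent thickenings do not change the \'etale site. A \emph{twisted sheaf} will mean a coherent sheaf of weight one on $\cG$. On the special fibre, such a sheaf has the form $F\otimes M^{1/m}$ with $F$ coherent on $Y\times Y$. In the rest of this section, ``torsion'' means $t$-power torsion.

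\begin{lemma}\label{lem:deform}
\leavevmode
\begin{enumerate}
\item The complex $P\otimes M^{1/m}$ extends to a perfect complex $\cP$ on $\cG$.
\item If a twisted sheaf without torsion has special fibre $F\otimes M^{1/m}$, then the class $\ch(F)\exp(c_1(M)/m)$ is invariant.
\end{enumerate}
\end{lemma}

\begin{proof}
The Hodge filtration of a nearby fibre is the translate of that of $Y$ by any element of $\Spin(\rH^2(Y,\CC))$ carrying one period to the other. So the locus where a rational class of degree $2p$ on $Y\times Y$ lies in $F^p$ is Zariski closed in the period quadric. By the choice of $\cY$, the class stays in $F^p$ along $\cY\times_R\cY$ if and only if it is a Hodge class for all periods, that is, if and only if it is invariant.

We use Pridham's theorem \cite[Introduction]{Pr}, which is valid for smooth Artin stacks and in particular for $\mu_m$-gerbes. Consider a square-zero extension of Artinian bases, and a perfect complex over the smaller base. The theorem says that $\ch_p$ stays in $F^p$ if and only if the obstruction to lifting the complex is killed by the semiregularity map
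\[
\sigma_{p-1}:\Ext^2\longrightarrow\rH^{p+1}(\Omega^{p-1}).
\]
Here we have used the degeneration of the Hodge--de Rham spectral sequence. Assertion (2) follows.

By \eqref{eq:inv}, assertion (1) follows once $\bigoplus_p\sigma_p$ is shown to be injective on $\Ext^2(P,P)$. Indeed, the twist by $M^{1/m}$ only multiplies this map by an invertible class. The Serre dual of $\bigoplus_p\sigma_p$ is contraction of polyvector fields with the exponential of the Atiyah class. Under the Hochschild--Kostant--Rosenberg isomorphism, it is the evaluation map
\[
\mathrm{HH}^{4n-2}(Y\times Y)\longrightarrow\Ext^{4n-2}(P,P);
\]
see \cite[\S4]{Ca} and \cite{BF}. This map is surjective, because $\Phi$ is an equivalence and so $\mathrm{HH}^*(Y)\otimes1$ already maps isomorphically to $\Ext^*(P,P)$.
\end{proof}

Let $\cF^j$ be $\cH^j(\cP)$ modulo torsion, and write its special fibre as $F^j\otimes M^{1/m}$. The derived restriction of a torsion sheaf to the special fibre has class zero. Hence
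\begin{equation}\label{eq:class}
[P]=\sum_j(-1)^j[F^j]\quad\text{in }K_0(Y\times Y).
\end{equation}

\begin{lemma}\label{lem:point}
Let $R'$ be a complete discrete valuation ring dominating $R$, and let $y:\Spf R'\to\cY$ be an $R$-morphism. Let $E$ be the derived pullback of $\cP$ along $y\times\id$. Suppose that the cohomology sheaves of $E$, modulo torsion, are finite over $R'$. Then the sum of their ranks over $R'$ is one.
\end{lemma}

\begin{proof}
Let $K'$ be the fraction field of $R'$. Up to the twist, the special fibre $E_0$ is the image under $\Phi$ of a point over the residue field. So $E_0$ is simple and has no negative self-extensions. By semicontinuity, $R\Hom(E,E)\otimes K'$ has no cohomology in negative degrees, and has dimension at most one in degree zero.

Choose an affine open $\Spf B$ of $\cY_{R'}$ that contains the finite supports and on which the gerbe is trivial. Then $E$ gives a complex of $B[1/t]$-modules with cohomology of finite length, whose endomorphism complex is $R\Hom(E,E)\otimes K'$. This complex is nonzero, since $E_0$ has nonzero Mukai vector. By the usual characterization of point objects \cite[Lemma 4.5]{Hu06}, it is a shift of a residue field. That field is $K'$, by the bound in degree zero.
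\end{proof}

\subsection{Proof of Theorem \ref{thm:rigid}}
\emph{Step 1: the supports.} There are no nonzero invariants in $\rH^2(Y\times Y)$. So Lemma \ref{lem:deform}(2) gives
\[
m\,c_1(F^j)=-\rank(F^j)\,c_1(M).
\]
Since $c_1(M)$ is primitive, $m$ divides $\rank F^j$. By semicontinuity $\rank F^j<m$, and thus $\rank F^j=0$.

Filter $\cF^j$ by codimension of support. The quotients are pure and have no torsion, so their special fibres have supports of pure dimension. The cycle of each special fibre is the leading term of an invariant class. By Lemma \ref{lem:cycles}, the support of $F^j$ is a finite union of points, fibres, and possibly the diagonal.

\emph{Step 2: there are no fibres.} Let $Z$ be the sum of the $2n$-dimensional cycles of all the $F^j$. Apply Lemma \ref{lem:point} to the completed local ring of $\cY$ at the generic point of $Y$. This base change is flat, so the lemma says that $Z$ has degree one over the first factor. The transpose of $P$ is also the kernel of an equivalence, so $Z$ has degree one over the second factor too. Therefore
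\[
Z=\Delta\qquad\text{or}\qquad Z=\{y\}\times Y+Y\times\{y'\}.
\]
In the second case, \eqref{eq:class} shows that the degree-preserving part of $\Phi^{\rH}$ kills $\rH^2(Y)$. This is impossible, as $\Phi^{\rH}$ is graded and invertible. Hence $Z=\Delta$, and every $\cF^j$ has support finite over the first factor.

\emph{Step 3: the class of $P$.} Let $\Spf A$ be a small affine open of the first factor. Over it, the supports lie in an affine open $W$ on which the gerbe is trivial. The complex $C=R\Gamma(W,\cP)[1/t]$ has finitely generated cohomology over the regular domain $A[1/t]$. Each maximal ideal of $A[1/t]$ gives a morphism $\Spf R'\to\cY$ with $R'$ finite over $R$. By Lemma \ref{lem:point}, the derived fibre of $C$ there is one-dimensional. So $C$ is a shift of an invertible module.

It follows that only one $\cF^j$ is nonzero; call it $\cF$. The finite $A$-module $\Gamma(W,\cF)$ embeds in an invertible $A[1/t]$-module. Since $A$ is normal, its endomorphism ring is $A$. Thus $\cO(W)$ acts on it through $A$, and the schematic support of $\cF$ is a section of the first projection, with special fibre $\Delta$.

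On this copy of the regular formal scheme $\cY$, the double dual of $\cF$ is invertible, and $\cF^{\vee\vee}/\cF$ is torsion. Hence $[P]=\pm[\Delta_*L']$ for a line bundle $L'$ on $Y$. As $\Phi^{\rH}$ is graded, $L'$ is trivial. Then $\Phi^{\rH}=\pm\id$, which forces $\epsilon=1$. \qed

\section{Bloch's conjecture for tautological autoequivalences}\label{sec:taut}

\subsection{Tautological kernels}
Let $R^*(S^k)\subset\CH^*(S^k)$ be the subring generated by the pullbacks of divisors on $S$, of $o$, and of the diagonal of $S^2$. We recall what follows from the relations of Beauville and Voisin \cite{BV}; see \cite[\S2]{Vo08}. The ring $R^*(S^k)$ is spanned by the monomials in these generators in which each index occurs at most once. It contains the Chern classes of the factors. These rings are stable under pullback and pushforward along projections and diagonal embeddings.

Let $K$ be a bounded $\fS_n\times\fS_n$-equivariant complex of coherent sheaves on $S^n\times S^n$. The fixed locus of $g\in\fS_n\times\fS_n$ is a partial diagonal $i:S^l\to S^{2n}$. Put
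\[
\tr_gK=\sum_\zeta\zeta\cdot[(Li^*K)_\zeta]\in K_0(S^l)\otimes\CC,
\]
where the subscript denotes the $\zeta$-eigenspace of $g$.

\begin{definition}
The complex $K$ is \emph{tautological} if $\ch(\tr_gK)\in R^*(S^l)\otimes\CC$ for all $g$. An autoequivalence $\Phi$ of $\rD^b(Y)$ is tautological if the kernel of $b^{-1}\Phi b$ is.
\end{definition}

This depends only on the class of the kernel of $\Phi$ in $K_0(Y\times Y)$. For $n=1$ it means that the Chern character of the kernel lies in $R^*(S^2)$.

\begin{lemma}\label{lem:conv}
\leavevmode
\begin{enumerate}
\item A convolution of tautological kernels is tautological.
\item An autoequivalence $\Psi$ of $\rD^b(S)$ is tautological if and only if $\Psi^{[n]}$ is.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Taking invariants amounts to averaging traces. The Lefschetz--Riemann--Roch formula \cite{BFQ} therefore gives
\[
\tr_{(g_1,g_3)}(K'\circ K)=\frac1{n!}\sum_{g_2\in\fS_n}p_{13*}\Big(\tr_{(g_1,g_2)}K\cdot\tr_{(g_2,g_3)}K'\cdot\eta_{g_2}^{-1}\Big).
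\]
Here $\eta_{g_2}$ is the trace of $g_2$ on the alternating sum of the exterior powers of the conormal bundle of $(S^n)^{g_2}$. The eigenbundles of this conormal bundle are sums of pullbacks of $\Omega_S$. So $\ch(\eta_{g_2})$ is a unit of $R^*\otimes\CC$, and Riemann--Roch for $p_{13}$ proves (1).

(2) Let $Q$ be the kernel of $\Psi$. The trace of a $k$-cycle on $Q^{\otimes k}$ is the Adams operation $\psi^k[Q]$ \cite{At}. So each trace of $\bigoplus_\tau(1\times\tau)^*Q^{\boxtimes n}$ is a sum of exterior products of classes $\psi^k[Q]$. For $g=(c,c)$ with $c$ an $n$-cycle, the trace is $n\psi^n[Q]$. Since $\ch_j(\psi^kQ)=k^j\ch_j(Q)$, both implications follow.
\end{proof}

\subsection{Sheaves built from diagonals}
To treat the twist by $\cO(\delta)$ we need a d\'evissage along diagonals. Let $I$ be a partition of $\{1,\dots,k\}$ into $l$ blocks. Let $\Delta_I\cong S^l$ be the corresponding diagonal in $S^k$, and let $\cI$ be its ideal. Let $U_I\subset S^k$ be the open set where coordinates from different blocks are distinct, and put $\Delta_I^\circ=\Delta_I\cap U_I$.

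A \emph{tensor bundle} on $\Delta_I$ is a bundle $\Sym^{a_1}T_S\boxtimes\dots\boxtimes\Sym^{a_l}T_S$. We have $\Omega_S\cong T_S$, and $\rH^0(S,\Sym^aT_S)=0$ for $a>0$ \cite{Ko}. So tensor bundles are simple, and there are no nonzero maps between distinct ones. The same holds on $\Delta_I^\circ$, whose complement in $\Delta_I$ has codimension at least two.

Let $\cT_I$ be the category of coherent sheaves on $U_I$ that are iterated extensions of tensor bundles on $\Delta_I^\circ$. By the orthogonality just noted, $\cT_I$ is closed under kernels and cokernels \cite[1.2]{Ri}. It is also closed under $\Tor$, since the conormal bundle of $\Delta_I$ is a sum of tensor bundles.

Call a coherent sheaf $F$ on $S^k$ \emph{diagonal} if, for every $I$, the inverse system $(F/\cI^rF)_r$ on $U_I$ is isomorphic as a pro-object to an inverse system in $\cT_I$. Tensor bundles on the $\Delta_I$ are diagonal. By the Artin--Rees lemma, forming this pro-object is exact and commutes with $\Tor$. Hence diagonal sheaves are closed under kernels, cokernels and $\Tor$.

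\begin{lemma}\label{lem:diag}
If $F$ is diagonal, then $\ch(F)\in R^*(S^k)$.
\end{lemma}

\begin{proof}
On $U_I$, the sheaf $F/\cI F$ is a retract of $G/\cI G$ for some $G\in\cT_I$, so it lies in $\cT_I$. Thus the support of $F$ is a union of diagonals. Let $\Delta_I$ be one of its components. On $U_I$ there is a surjection from $F$ to a tensor bundle $V$ on $\Delta_I^\circ$. By Hartogs' theorem it extends to a map from $F$ to the bundle $V$ on $\Delta_I$.

The kernel and cokernel of this map are diagonal. The kernel has smaller length at the generic point of $\Delta_I$, and the cokernel has smaller support. By induction, $[F]$ is an integral combination of tensor bundles on diagonals. Their Chern characters lie in $R^*(S^k)$.
\end{proof}

Call a vector bundle on $Y$ \emph{natural} if it is obtained from $T_Y$, $\cO_S^{[n]}$ and $\mu_*\cO_X$ by duals, tensor products and exterior powers.

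\begin{lemma}\label{lem:natural}
If $V$ is natural, then the functors $b^{-1}(V\otimes b(-))$ and $R\nu_*\mu^*(V\otimes b(-))$ have tautological kernels.
\end{lemma}

\begin{proof}
We have $b^{-1}=R\nu_*(\omega_\mu\otimes\mu^*(-))$. So both kernels have the form $Rh_*G$, where
\[
h=\nu\times\nu:X\times_YX\to S^{2n},
\]
and $G$ is the pullback from the second factor of $\omega_\mu\otimes\mu^*V$ or of $\mu^*V$. We claim that the sheaves $R^jh_*G$ are diagonal. By the theorem on formal functions, in its form for pro-objects, it suffices to show that $R^jh_*(G/\cI^rG)$ lies in $\cT_I$ over $U_I$.

Let $D\subset U_I$ be the subscheme defined by $\cI^r$. Retract it onto $\Delta_I^\circ$ by choosing one coordinate in each block. Over a point $(x_1,\dots,x_l)$ of $\Delta_I^\circ$, the subschemes of $S$ parametrized by $h^{-1}(D)$ lie in an infinitesimal neighbourhood of bounded order of $\{x_1,\dots,x_l\}$. Moreover, the constructions of $Y$, $X$, $\omega_\mu$ and $V$ are compatible with \'etale changes of coordinates on $S$. Therefore $D$, $h^{-1}(D)$ and $G/\cI^rG$ are bundles over $\Delta_I^\circ$, associated with the principal bundle of jets, of some fixed order, of local coordinates at $x_1,\dots,x_l$.

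Consequently $R^jh_*(G/\cI^rG)$ is associated with a finite-dimensional algebraic representation of the structure group, compatibly with its $\cI$-adic filtration. This group is an extension of $\mathrm{GL}_2^l$ by a unipotent group. Since $K_S$ is trivial, its irreducible representations give tensor bundles. This proves the claim.

Now let $g$ have fixed locus $\Delta_I$. The eigensheaves of $g$ on $\Tor_a(R^jh_*G,\cO_{\Delta_I})$ are diagonal. Apply Lemma \ref{lem:diag} to them, and push forward along a projection retracting $S^{2n}$ onto $\Delta_I$. This gives $\ch(\tr_gRh_*G)\in R^*(\Delta_I)\otimes\CC$.
\end{proof}

\begin{proposition}\label{prop:standard}
Standard autoequivalences are tautological.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:conv}(1), it suffices to check the generators and their inverses. Shifts and the sign involution are clear. The twists by $\cO(\pm\delta)=\det(\cO_S^{[n]})^{\mp1}$ are covered by Lemma \ref{lem:natural}. The twist by the line bundle induced by $L\in\mathrm{Pic}(S)$ is $(L\otimes-)^{[n]}$, so it is covered by Lemma \ref{lem:conv}(2).

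If $E$ is a spherical vector bundle on $S$, then $c_2(E)$ is a multiple of $o$ \cite{Hu10,Vo15}. The kernels of $T_E^{\pm1}$ have class $[\cO_\Delta]-[E^\vee\boxtimes E]$, so Lemma \ref{lem:conv}(2) applies again.
\end{proof}

\subsection{The action on zero-cycles}

\begin{proposition}\label{prop:zero}
Let $n\geq1$, and let $\Phi$ be tautological. Then $\Phi^{\CH}=\lambda_i(\Phi)\cdot\id$ on $\CH_0(Y)_i$ for all $i$.
\end{proposition}

\begin{proof}
Let $\pi:Y\to S^{(n)}$ and $\varpi:S^n\to S^{(n)}$ be the natural maps. There is a $\QQ$-linear combination $\theta$ of natural bundles such that
\[
\ch(\theta)\ch(\mu_*\cO_X)\td(Y)=\sqrt{\td(Y)}.
\]
Indeed, the inverse of $[\mu_*\cO_X]$ in $K_0(Y)_\QQ$ is a polynomial in $[\mu_*\cO_X]$, and each $\ch_j(T_Y)$ is a combination of the classes $\ch(\psi^kT_Y)$. Since $\pi\mu=\varpi\nu$, Riemann--Roch gives
\begin{equation}\label{eq:rr}
\pi_*v(E)=\varpi_*\big(\ch(R\nu_*\mu^*(\theta\otimes E))\td(S^n)\big)\qquad\text{for }E\in\rD^b(Y).
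\end{equation}

Let $x=(x_1,\dots,x_n)$ have distinct entries, and let $y\in Y$ be the corresponding point. Such points generate $\CH_0(Y)$, and $b$ sends the structure sheaf of the orbit of $x$ to $\cO_y$. By Lemmas \ref{lem:conv} and \ref{lem:natural}, the functor $R\nu_*\mu^*(V\otimes\Phi b(-))$ has a tautological kernel for every natural $V$. Take $E=\Phi(\cO_y)$ in \eqref{eq:rr} and keep the zero-dimensional part. We obtain a class $\gamma\in R^{2n}(S^n\times S^n)$, independent of $x$, with
\[
\pi_*\Phi^{\CH}[y]=\varpi_*\gamma_*[x].
\]

Expand $\gamma$ in monomials in which no index is repeated. A monomial kills zero-cycles unless every source index occurring in it is joined by a diagonal to a target index. In that case all other target indices carry $o$, for reasons of codimension. Averaging over the orderings of $x$, we find that $\Phi^{\CH}=\sum_kc_kA_k$ with $c_k\in\QQ$, where $A_k$ is a correspondence acting on $\CH_0(S^{(n)})$ by
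\[
(x_1,\dots,x_n)\longmapsto\sum_{j_1<\dots<j_k}(x_{j_1},\dots,x_{j_k},o,\dots,o).
\]
By multilinearity, $A_k$ acts on $\CH_0(Y)_i$ as $\binom{n-i}{k-i}$, which is zero for $k<i$. Pulling back to $S^n$ shows that $A_k^*\sigma^i=\binom{n-i}{k-i}\sigma^i$ as well. By Mumford's theorem \cite[Proposition 10.24]{Vo03}, correspondences that agree on $\CH_0$ agree on holomorphic forms. Hence $\sum_kc_k\binom{n-i}{k-i}=\lambda_i(\Phi)$.
\end{proof}

\section{Generators of the stable orthogonal group}\label{sec:arith}

\subsection{Notation and statement}
Let $\Sigma$ be an even lattice of signature $(1,k)$, and put $N=U\oplus\Sigma$, with coordinates as in \S\ref{ss:lattice}. Let $\tO(N)$ be the group of isometries acting trivially on $N^\vee/N$. Write $s_v$ for the reflection in $v$, and set
\[
w=s_{e+f},\qquad\iota=-\id_U\oplus\id_\Sigma,\qquad B'_a=wB_aw .
\]
Thus $\rO(U)=\{1,w,\iota,w\iota\}$. Let $E$ be the group generated by the $B_a$ and $B'_a$ with $a\in\Sigma$. A subscript $p$ denotes the same constructions over $\ZZ_p$.

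\begin{theorem}\label{thm:arith}
Suppose that $\rank\Sigma\geq3$, or that $\Sigma$ is anisotropic of rank two. Fix $H\in\Sigma$ with $q(H)=d>0$. Then every element of $\tO(N)$ lies in $E\cdot s_\rho\cdot\rO(U)$ for some $\rho=(r,cH,s)\in N$ with $r>0$ and $\rho^2=-2$.
\end{theorem}

\subsection{The local groups}

\begin{lemma}\label{lem:local}
For every prime $p$ we have $\tO(N_p)=E_p\cdot\rO(U_p)$.
\end{lemma}

\begin{proof}
The right-hand side is a group $G_p$, because $\rO(U_p)$ normalizes $E_p$. By \cite[Theorem 6.9$(2')$]{LYZ}, which rests on \cite[Satz 2]{Kn81}, the group $\tO(N_p)$ is generated by the $\iota B_a$ and the reflections $s_v$ with $q(v)\in\ZZ_p^\times$. So we must show that these reflections lie in $G_p$.

First, for any $\Sigma_p$, the group $G_p$ is transitive on pairs of isotropic vectors with product $-1$. Indeed, let $(r,x,s)$ be the first vector of such a pair. If neither $r$ nor $s$ is a unit, then some $(x,a)$ is a unit, and $B_a$ makes $s$ a unit. Using $w$, we may assume that $r$ is a unit. Then $B_{-x/r}$ and an element of $\rO(U_p)$ carry the vector to $e$. Finally, some $B'_a$ carries the second vector to $f$ while fixing $e$.

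Now let $v=(r,a,s)$ with $q(v)$ a unit. If $r$ or $s$ is a unit, then $G_p$ moves $v$ into $U_p$, so $s_v\in G_p$. Otherwise $q(a)$ is a unit. By the case just treated, $s_{(1,a,0)}\in G_p$. This reflection fixes $e$ and induces $s_a$ on $e^\perp/e=\Sigma_p$. It therefore equals $B'_{a'}s_a$ for some $a'$, and so $s_a\in G_p$. Applying the transitivity statement to $U_p\oplus\ZZ_pa$ now gives $s_v\in G_p\cdot\{1,s_a\}=G_p$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:arith}}
We work in the spin group $\mathbf G=\Spin(N_\QQ)$, inside the Clifford algebra with relations $v\cdot v=-q(v)$. There $ef+fe=1$, and $\Spin(U_\QQ)$ is the torus of elements
\[
t(u)=u\,ef+u^{-1}fe,\qquad\text{with }t(-1)=-1.
\]
The $B_a$ and $B_a'$ have unique unipotent lifts to $\mathbf G$. Let $\widetilde E$ and $\widetilde E_p$ be the groups that these lifts generate over $\ZZ$ and $\ZZ_p$. Let $K_p\subset\mathbf G(\QQ_p)$ be the preimage of $\tO(N_p)$. An element of $\mathrm{SO}(U_p)$ with trivial spinor norm is the image of some $t(u)$ with $u\in\ZZ_p^\times$. So Lemma \ref{lem:local} gives
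\begin{equation}\label{eq:Kp}
K_p=\widetilde E_p\cdot t(\ZZ_p^\times).
\end{equation}

The group $\mathbf G$ is isotropic and almost simple over $\QQ$, and has real rank two. When $\rank\Sigma=2$, it is $\mathrm{SL}_2$ over a real quadratic field; this is where anisotropy is used. We need two classical theorems.
\begin{itemize}
\item Finite index subgroups of the integral points of two opposite horospherical $\QQ$-subgroups generate an arithmetic subgroup (Raghunathan--Venkataramana; see \cite[Proposition 4.10]{BM}). Thus $\widetilde E$ is arithmetic.
\item Every arithmetic subgroup of $\mathbf G(\QQ)$ is a congruence subgroup. See \cite{Se} for $\rank\Sigma=2$, and \cite{Kn79,Ra,PR} for $\rank\Sigma\geq3$.
\end{itemize}
By these and strong approximation, the closure $C$ of $\widetilde E$ in $\prod_pK_p$ is open, and $\widetilde E=C\cap\mathbf G(\QQ)$. Since $\Sigma$ is dense in $\prod_p\Sigma_p$, we have $C=\prod_pC_p$, where $C_p$ is the closure of $\widetilde E_p$. By \eqref{eq:Kp}, $C$ is normal in $\prod_pK_p$. Choose a multiple $D$ of $4d$ such that $t(u)\in C$ for all $u\in\widehat\ZZ^\times$ with $u\equiv1\bmod D$. Then $C_p=K_p$ for $p\nmid D$.

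Let $\gamma\in\tO(N)$. By Lemma \ref{lem:local}, its spinor norm is a unit at every prime, so it is $\pm1$. The four elements of $\rO(U)$ realize all four combinations of determinant and spinor norm. After multiplying $\gamma$ on the right by one of them, we can lift it to $\widetilde\gamma\in\mathbf G(\QQ)$. By \eqref{eq:Kp}, we have $\widetilde\gamma\in Ct(u)$ for some $u\in\widehat\ZZ^\times$.

The Kronecker symbol $\left(\frac{-4d}{\cdot}\right)$ is an odd character modulo $D$, so it takes the value $1$ at one of $\pm u$. By Dirichlet's theorem, there is a prime $r\equiv\pm u\bmod D$ modulo which $-d$ is a nonzero square. Choose integers $c,s$ with $dc^2+1=rs$, and put $\rho=(r,cH,s)$. Then $\rho^2=-2$.

For $p\mid D$ the integer $r$ is a $p$-adic unit, and
\[
\rho=B_{cH/r}(re+r^{-1}f),\qquad(re+r^{-1}f)\cdot(e+f)=t(r).
\]
Since $e+f$ and $t(r)$ normalize $\widetilde E_p$, the Clifford product $\rho\cdot(e+f)$ lies in $C_pt(r)$. For $p\nmid D$ it lies in $K_p=C_p$. Hence $\pm\rho\cdot(e+f)\in Ct(u)$, and so $\widetilde\gamma\in\pm\widetilde E\,\rho\cdot(e+f)$. This gives $\gamma\in Es_\rho w$. \qed

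\section{Proofs of the main results}\label{sec:proof}

\subsection{Proof of Theorem \ref{thm:gen}}
Let $\Phi$ be (anti-)symplectic. The reflection in $(0,\delta,0)$ acts as $-\id$ on $\Lambda^\vee/\Lambda$. By Lemma \ref{lem:disc}, after composing with the sign involution if necessary, we may assume that $g_\Phi$ acts trivially on $\Lambda^\vee/\Lambda$. Every $x\in N^\vee$ is the orthogonal projection of some $x'\in\Lambda^\vee$. As $g_\Phi$ fixes $T$, we have $g_\Phi x-x=g_\Phi x'-x'\in N$. Thus $g_\Phi|_N\in\tO(N)$.

For $n\geq2$, condition \eqref{star} says exactly that $\Sigma=\NS(S)\oplus\langle2-2n\rangle$ satisfies the hypothesis of Theorem \ref{thm:arith}. Apply that theorem with an ample class $H$ on $S$. The vector $\rho$ is the Mukai vector of a spherical vector bundle \cite{Ku}, and $e+f$ is that of $\cO_S$. By Theorem \ref{thm:beck}(2), there is a standard $\Phi'$ such that $\Phi_0=\Phi'^{-1}\Phi$ has isometry $\id$ or $\iota$.

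Suppose that the isometry is $\iota$. Let $j$ fix $\alpha$ and $\beta$ and act as $-\id$ on $\rH^2$. Then
\[
-\iota=B_{-\delta/2}\,j\,B_{\delta/2}=B_{-\delta}\,j .
\]
So $\cO(\delta)\otimes\Phi_0(-)$ has isometry $\pm j$, contradicting Theorem \ref{thm:rigid}. Hence the isometry is $\id$. By Theorem \ref{thm:rigid} again, the kernel of $\Phi_0$ has class $\pm[\cO_\Delta]$. A shift of $\Phi'$ absorbs the sign. \qed

\subsection{Proof of Theorem \ref{thm:main}}
If $n\geq2$, then $\Phi$ is tautological by Theorem \ref{thm:gen} and Proposition \ref{prop:standard}. If $n=1$, choose $n'\in\{2,3\}$ such that $(S,n')$ satisfies \eqref{star}. This is possible because $d$ and $2d$ are not both squares. By Theorem \ref{thm:beck}(2), the functor $\Phi^{[n']}$ is (anti-)symplectic, hence tautological. So $\Phi$ is tautological by Lemma \ref{lem:conv}(2). In both cases Proposition \ref{prop:zero} gives the action on zero-cycles.

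It remains to compute $\lambda_i(\Phi)$. For $n=1$ we take $g_\Phi=\pm\Phi^{\rH}$, normalized as before. Let $a$ be the coefficient of $\beta$ in $g_\Phi\beta$, for the decomposition $\QQ\alpha\oplus\rH^2\oplus\QQ\beta$. By duality, $\lambda_i(\Phi)$ is the scalar by which the degree-preserving part of $\Phi^{\rH}$ acts on the line $\rH^{2n-2i,2n}(Y)$. In $\Sym^n\tH_\CC$ this line is spanned by $\bar\sigma^i\beta^{n-i}$. Its image under $\Phi^{\rH}$ is $\pm\bar\sigma^i(g_\Phi\beta)^{n-i}$, so $\lambda_i(\Phi)=\pm a^{n-i}$.

For $n=i=1$ we obtain the ``only if'' part of Conjecture \ref{conj}. The converse follows from Mumford's theorem, since a Hodge isometry of $T$ is determined by its action on $\sigma$. \qed

\subsection{Proof of Corollary \ref{cor:lin}}
Suppose that $\sum_ja_jv(P_j)=0$ in cohomology. Let $z$ be the equivariant $K$-class on $S^{2n}$ corresponding to $\sum_ja_j[P_j]$. It vanishes in rational equivariant topological $K$-theory, so each $\ch(\tr_gz)$ is homologically trivial. By the previous proof, this class lies in $R^*(S^l)\otimes\CC$ for some $l\leq2n$.

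The cycle class map is injective on $R^*(S^l)$ if $l\leq2\rank T+1$ \cite[\S2]{Vo08}. It is injective for all $l$ if $S$ has finite-dimensional motive \cite{Yi}. So all the $\tr_gz$ vanish. These traces detect equivariant algebraic $K$-theory with complex coefficients \cite{Vi}. Hence $z=0$. \qed

\subsection{The remaining case}\label{ss:open}
We expect Theorem \ref{thm:main} to hold without \eqref{star}, but we have not proved this. If \eqref{star} fails, then $\NS(Y)$ is isotropic of rank two and $\mathbf G=\mathrm{SL}_2\times\mathrm{SL}_2$. Neither of the two classical theorems used in Section \ref{sec:arith} holds for this group. Sections \ref{sec:rigid} and \ref{sec:taut} do not use \eqref{star}. So for these pairs the conclusion of Theorem \ref{thm:main} still holds whenever $g_\Phi$ is the isometry of a standard autoequivalence.

\end{document}
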